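\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hp}{\mathbf{H}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Strong solutions of reflecting SDEs with Kato class drifts in planar Lipschitz domains:\\ the critical Lipschitz constant is one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} Consider the reflecting stochastic differential equation $\mathrm{d}X_t=\mathrm{d}W_t+b(t,X_t)\dd t+\n(X_t)\dd L_t$ in the planar domain above the graph of a function with Lipschitz constant $\kappa$. For $b=0$ the equation is weakly well posed for every $\kappa$, and it is known to be strongly well posed when $\kappa\le1$. We show that $1$ is the true threshold. For every $\kappa>1$ we construct a domain in which normally reflecting Brownian motion is not a strong solution and pathwise uniqueness fails, from every starting point. For $\kappa<1$ we prove strong existence and pathwise uniqueness for every time dependent drift with $|b|^2$ in a Kato class $\K_{2,\alpha}$, $\alpha<2$. Both proofs turn on whether the difference of the harmonic coordinates of two solutions can change sign without the solutions meeting.

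\tableofcontents

\section{Introduction}

This article deals with strong solutions of the reflecting stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x+W_t+\int_0^tb(s,X_s)\dd s+\int_0^t\n(X_s)\dd L_s,\qquad t\ge0,
\end{equation}
in a planar domain
\[
D=\{(x_1,x_2):x_2>\varphi(x_1)\},\qquad |\varphi(s)-\varphi(s')|\le\kappa|s-s'|.
\]
We call such a $D$ a \emph{$\kappa$-domain}. Here $W$ is a planar Brownian motion, $b$ is a Borel vector field, $\n$ is the inward unit normal and $L$ is the boundary local time. The equation has two singular drifts: the function $b$, and the vector measure obtained by multiplying arc length on $\partial D$ by $\n$.

\medskip

When there is no boundary, the theory of strong solutions with singular drift goes back to Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. Krylov and R\"ockner \cite{KR} treated subcritical $L_p$-$L_q$ drifts. Yang and Zhang \cite{YZ}, whose paper is our starting point, enlarged this class to all $b$ with $|b|^2$ in a Kato class $\K_{d,\alpha}$, $\alpha<2$. Critical drifts were studied in \cite{RZ,KM,LZ}. Hess-Childs and Rowan \cite{HR} and Luo and Zhao \cite{LZ} recently found time dependent drifts for which the weak solution is unique but not strong.

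All of these positive results require a locally square integrable drift, so none of them covers the reflection term. That term has been handled by geometric assumptions. Strong well-posedness holds in convex domains \cite{Ta}, in smooth domains \cite{LS}, and in $C^{1+\gamma}$ domains with $\gamma>1/2$ \cite{BB2}. Singular drifts in smooth domains were considered in \cite{YZ2}. For Lipschitz boundaries, Bass, Burdzy and Chen \cite{BBC} and Bass and Burdzy \cite{BB1} proved strong existence and pathwise uniqueness in the plane when $b=0$ and $\kappa\le1$. Their proofs rely on a partial order, which is preserved neither by a general drift nor by a steeper boundary. For \emph{oblique} reflection in a quadrant, pathwise uniqueness can fail \cite{BB3}.

\medskip

Weak solutions, in contrast, do not depend on the size of $\kappa$. Reflecting Brownian motion exists and is unique in law in every Lipschitz domain \cite{BH1,BH2,Ba,BBC}. This leaves the following question, which to our knowledge has remained open in the plane since \cite{BBC,BB1}.

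\medskip

Is normally reflecting Brownian motion in a Lipschitz domain always a strong solution, and does it remain one when a Kato class drift is added?

\medskip

We show that both answers are positive for $\kappa<1$ and negative for every $\kappa>1$. The counterexample has no drift, and its boundary is real analytic outside a Cantor set.

Let $f$ map $D$ conformally onto the upper half-plane. If $b=0$ and $X,Y$ are solutions driven by the same Brownian motion, then $M=\re f(X)-\re f(Y)$ is a local martingale. For $\kappa<1$ we use the Zvonkin transformation of \cite{YZ} to confine $X-Y$ to a double cone, and we construct a substitute for $\re f$ that is adapted to the drift and monotone along that cone. The proof ends by exchanging the two solutions, an idea taken from \cite{BB1}.

For $\kappa>1$ the sign of $M$ can change while $X\ne Y$. A visit to the boundary projects $X-Y$ onto the tangent line (compare \cite{BCJ}), and two tangent directions can now form an obtuse angle. We place steep bumps on the boundary at a sequence of scales. A Lipschitz graph is differentiable almost everywhere, so the bumps must become sparse. The main point is that sparseness does no harm: each scale amplifies the local time of $M$ at zero by a fixed factor, and this exponential gain outweighs the polynomial cost of finding a bump. Lower bounds on the local time of the difference of two solutions appear in the counterexamples of Barlow \cite{Bar} and Tsirelson \cite{Ts}, and separation through a cascade of scales is the mechanism of \cite{HR}.

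\medskip

Section 2 contains the main result and examples. Section 3 transfers the equation to the half-plane and treats weak solutions. Section 4 studies two Kolmogorov equations, which are used in Section 5 to prove the positive result. The counterexample is constructed in Section 6 and analysed in Section 7.

\section{Statement of the main result}

We identify $\R^2$ with the complex plane. The letters $c,C$ denote positive constants that may change from line to line. We first recall the Kato classes of \cite{YZ} in dimension two.

\begin{dfn}
Let $0<\alpha\le2$. A Borel function $F$ on $(0,\infty)\times\R^2$, extended by zero to negative times, belongs to $\K_{2,\alpha}$ if for every $c>0$ and both signs
\[
\lim_{T\to0}\ \sup_{t\ge0,\,x\in\R^2}\int_0^T\int_{\R^2}s^{-\frac{4-\alpha}2}e^{-c|x-y|^2/s}|F(t\pm s,y)|\dd y\dd s=0 .
\]
We call $b$ a \emph{Kato drift} if for every $T>0$ there is $\alpha\in(0,2)$ with $|b|^2I_{(0,T)}\in\K_{2,\alpha}$.
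\end{dfn}

The normal $\n$ is defined only almost everywhere on $\partial D$, so we follow \cite{BBC,BB1} in our notion of solution.

\begin{dfn}
Let $W$ be a Brownian motion in a filtration satisfying the usual conditions. A \emph{solution} of \eqref{sde} consists of continuous adapted processes $X$ and $L$ satisfying \eqref{sde}, such that $X$ takes values in $\overline D$, $\int_0^t|b(s,X_s)|^2\dd s<\infty$ for all $t$, $L$ is nondecreasing, and
\[
\int_0^\infty I_B(X_s)\dd L_s=0\quad\text{a.s.}
\]
for $B=D$ and for every Borel set $B\subset\partial D$ of zero length. The solution is \emph{strong} if $X$ is adapted to the completed filtration of $W$.
\end{dfn}

\begin{thm}\label{main}
$(\mathrm{i})$ Let $\kappa<1$. For every $\kappa$-domain $D$, every Kato drift $b$ and every $x\in\overline D$, equation \eqref{sde} has a strong solution and pathwise uniqueness holds.

$(\mathrm{ii})$ Let $\kappa>1$. There is a $\kappa$-domain $D$ such that, for $b=0$ and every $x\in\overline D$, equation \eqref{sde} has two solutions $X,Y$ with the same filtration and the same Brownian motion for which
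\[
P(X=Y\text{ on }[0,T])<1\quad\text{for all }T>0,\qquad P(X=Y\text{ on }[0,\infty))=0 .
\]
The equation has no strong solution on any interval $[0,T]$, although its solution is unique in law.
\end{thm}

By \cite{BB1}, pathwise uniqueness and strong existence hold for $b=0$ in every $1$-domain. This gives the exact threshold.

\begin{cor}
Normally reflecting Brownian motion is a strong solution in every $\kappa$-domain if and only if $\kappa\le1$. The same is true of pathwise uniqueness.
\end{cor}

\begin{remark}
The product $D\times\R^{d-2}$ shows that pathwise uniqueness fails in some Lipschitz domain in every dimension $d\ge2$. The theorem does not decide the case $\kappa=1$ with $b\ne0$.
\end{remark}

\begin{exmp}
By \cite[Proposition 3.2]{YZ}, $b$ is a Kato drift if for some $p>2$
\[
\int_t^{t+r^2}\int_{B(x,r)}|b|^2\dd y\dd s\le Cr^p\qquad\text{for all }t\ge0,\ x\in\R^2,\ r<1 .
\]
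Thus (i) covers bounded drifts and the Krylov--R\"ockner class. It also covers drifts that blow up along the whole boundary, with $|b(t,x)|\le C(1+\operatorname{dist}(x,\partial D)^{-\gamma})$ and $\gamma<1/2$.
\end{exmp}

\section{Conformal coordinates and weak solutions}

In this section $D$ is any $\kappa$-domain. We put $\vartheta=\arctan\kappa>0$ and write $\Hp$ for the upper half-plane. We use two groups of classical facts.

First (see \cite{Ke}), there is a homeomorphism $g:\overline\Hp\to\overline D$, conformal in $\Hp$, with $|\arg g'|\le\vartheta$. Both $g$ and $f=g^{-1}$ preserve boundary sets of zero length. Their derivatives have finite nonzero nontangential limits almost everywhere, and $f'\n=i|f'|$ almost everywhere on $\partial D$.

Second, for $b=0$ and every starting point, \eqref{sde} is solved by reflecting Brownian motion, whose transition density is the Neumann heat kernel $p$ of $D$ \cite{BH1,BH2}. This kernel is continuous on $(0,\infty)\times\overline D\times\overline D$, and
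\begin{equation}\label{gauss}
p(t,x,y)+t|\partial_tp(t,x,y)|\le Ct^{-1}e^{-c|x-y|^2/t}.
\end{equation}
Indeed, after flattening the boundary and reflecting, \eqref{gauss} is the Gaussian bound for a uniformly elliptic operator in divergence form \cite{Da}.

Set $\sigma=1/g'$ and consider the following equation in $\overline\Hp$, where the product is complex:
\begin{equation}\label{half}
Z_t=z+\int_0^t\sigma(Z_s)\dd W_s+iK_t .
\end{equation}
Here $K$ is continuous and nondecreasing, $K_0=0$, and $K$ grows only when $Z\in\R$. We require that $Z$ spend zero time on $\R$. By L\'evy's theorem and Skorokhod's lemma,
\begin{equation}\label{clock}
Z_t=\beta_{a(t)},\qquad a(t)=\int_0^t|\sigma(Z_s)|^2\dd s,
\end{equation}
where $\beta$ is a standard reflecting Brownian motion in $\overline\Hp$.

\begin{lem}\label{conf}
Let $b=0$. If $X$ solves \eqref{sde}, then $Z=f(X)$ solves \eqref{half}, and the law of $(X,W)$ is determined by $x$. Conversely, if $g'$ and $1/g'$ are bounded and $Z$ solves \eqref{half}, then $g(Z)$ solves \eqref{sde}.
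\end{lem}

\begin{proof}
By Krylov's estimate for semimartingales \cite{Kr}, $X$ spends zero time in the null set $\partial D$. For real $\e\ne0$ let $f_\e$ be the primitive of $f'/(1+i\e f')$ that agrees with $f$ at $g(i)$. Since $|\arg f'|\le\vartheta$,
\[
|1+i\e f'|\ge\cos\vartheta\,\max(1,|\e f'|).
\]
So $f_\e'$ is bounded. The maps $f_\e\circ g$ are uniformly Lipschitz and their derivatives tend to $1$, hence $f_\e\to f$ locally uniformly on $\overline D$ as $\e\to0$. Apply It\^o's formula to $f_\e(X+i\eta)$ and let $\eta\downarrow0$. Since $L$ does not charge sets of zero length, bounded convergence gives
\[
f_\e(X_t)=f_\e(x)+\int_0^tf_\e'(X_s)\dd W_s+\int_0^t\frac{i|f'|}{1+i\e f'}(X_s)\dd L_s .
\]
The real part of the last integrand is $\e|f'|\re f'/|1+i\e f'|^2$, which has the sign of $\e$.

Stop $X$ on leaving a disc. Then $\re f(X)$ is a uniform limit of both submartingales and supermartingales, so it is a martingale, and the real part of the last integral tends to zero in $L^1$. Thus the real parts of the stochastic integrals converge uniformly in probability. By Fatou's lemma $\int_0^t|f'(X_s)|^2\dd s<\infty$, and dominated convergence gives the real part of \eqref{half}.

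The process $\im Z$ is nonnegative and has the increments of $\im\int f'(X)\dd W$ while it is positive. Hence $(\im Z-\eta)^+$ is a local submartingale for each $\eta>0$, and so is $\im Z$. By the occupation formula its martingale part does not move on its zero set. This proves \eqref{half}. In \eqref{clock} the function $a$ is the inverse of $\int_0^\cdot|g'(\beta_s)|^2\dd s$, and $W=\int I_\Hp(Z)g'(Z)\dd Z$. So the law of $(X,W)$ is determined.

For the converse, $K$ does not charge null subsets of $\R$, because the two coordinates of $\beta$ are independent. Apply It\^o's formula to $g(Z+i\eta)$ and let $\eta\downarrow0$. This gives \eqref{sde} with $\mathrm{d}L=|g'(Z)|\dd K$.
\end{proof}

\begin{prp}\label{weak}
Let $b$ be a Kato drift. Then \eqref{sde} has a solution. For every solution and every $T$, the law of $(X,W+\int_0^\cdot b(s,X_s)\dd s)$ on $[0,T]$ is absolutely continuous with respect to the law of $(X,W)$ for $b=0$.
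\end{prp}

\begin{proof}
For reflecting Brownian motion, \eqref{gauss} and Khasminskii's lemma show that $\int_0^T|b(s,X_s)|^2\dd s$ has all exponential moments. Girsanov's theorem then gives a solution. Given any solution, remove the drift by Girsanov's theorem up to the time at which $\int_0^t|b(s,X_s)|^2\dd s$ reaches $j$. The proof of Lemma \ref{conf} applies up to this stopping time and identifies the stopped law. Now let $j\to\infty$.
\end{proof}

\section{Kolmogorov equations associated with reflecting SDEs}

Throughout this section $\kappa<1$, so that $\vartheta<\pi/4$, and $|b|^2\in\K_{2,\alpha}$ with $\alpha<2$. Every smallness condition on $T$ below is uniform under shifts of $b$ in time.

The first equation is posed in the whole plane:
\begin{equation}\label{kol}
\partial_tu+\tfrac12\Delta u+(\nabla u)b=-b,\qquad u(T,\cdot)=0 .
\end{equation}
We quote the following from \cite[Lemmas 3.4--3.6, Propositions 3.2, 4.2 and 4.4]{YZ}. Given $\e>0$, for small $T$ equation \eqref{kol} has a mild solution $u\in C_b^{0,1}([0,T]\times\R^2;\R^2)$ with $\|\nabla u\|\le\e$. Moreover, there is $m\ge0$ with $m^2\in\K_{2,2}$ such that
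\begin{equation}\label{maxf}
\|\nabla u(t,x)-\nabla u(t,y)\|\le|x-y|\,(m(t,x)+m(t,y))
\end{equation}
whenever $|x-y|\le1$ and $(t,x),(t,y)$ lie outside a fixed null set.

\begin{lem}\label{zvon}
Every solution of \eqref{sde} satisfies $\int_0^Tm(s,X_s)^2\dd s<\infty$ and
\[
\mathrm{d}\bigl(X_t+u(t,X_t)\bigr)=\bigl(I+\nabla u(t,X_t)\bigr)\bigl(\mathrm{d}W_t+\n(X_t)\dd L_t\bigr),\qquad t\le T .
\]
\end{lem}

\begin{proof}
The first claim follows from \eqref{gauss} and Proposition \ref{weak}. Extend $u$ and $F=(I+\nabla u)b$ by zero beyond $T$. Let $u_j,F_j$ be their mollifications in space and forward in time. Then $\partial_tu_j+\frac12\Delta u_j=-F_j$, and $(u_j,\nabla u_j)\to(u,\nabla u)$ locally uniformly.

For reflecting Brownian motion, $E\int_0^T|F_j-F|(s,X_s)\dd s\to0$. Indeed, by \eqref{gauss} and the Kato condition, small times and distant points contribute little uniformly in $j$, and elsewhere $F_j\to F$ in $L^1$. By Proposition \ref{weak} the integral tends to zero in probability for every solution. We conclude by passing to the limit in It\^o's formula for $u_j$.
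\end{proof}

The second equation has a Neumann boundary condition. Its solutions need not be Lipschitz, and the right weight for their gradients is $|f'|$.

\begin{lem}\label{grad}
Let $G_t(x)=t^{-1}e^{-c|x|^2/t}$ with $c$ small. For $x\in\overline D$ and $t\in(0,1]$ there is $\rho=\rho(t,x)>0$, bounded in $t$ for each $x$, such that
\[
\int_DG_t(x-y)|f'(y)|^2\dd y\le C\frac{\rho^2}t
\]
and, if $x\in D$,
\[
|\nabla_xp(t,x,y)|\le C\frac{|f'(x)|}{\rho}\,G_t(x-y).
\]
\end{lem}

\begin{proof}
Put $\nu=2\vartheta/\pi<1/2$. The function $(g')^{1/\nu}$ has nonnegative real part, so the Schwarz--Pick lemma gives
\begin{equation}\label{pick}
\frac{|g'(w)|}{|g'(w')|}\le\Bigl(\frac{|w-\overline{w'}|^2}{\im w\,\im w'}\Bigr)^\nu,\qquad w,w'\in\Hp .
\end{equation}
Let $z=f(x)$. By \eqref{pick}, $\rho|g'(z+i\rho)|$ tends to $0$ as $\rho\to0$ and to $\infty$ as $\rho\to\infty$. Choose $\rho$ so that it equals $\sqrt t$. For $w\in\Hp$ with $|w-z|\le2\rho$ we get
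\begin{equation}\label{up}
|g'(w)|\le C\frac{\sqrt t}{\rho}\Bigl(1+\frac\rho{\im w}\Bigr)^\nu .
\end{equation}
Integrating along the path $z,\ z+i\rho,\ w+i\rho,\ w$ yields $|g(w)-x|\le C\sqrt t$ for $|w-z|\le\rho$.

Next let $|w-z|=s\rho$ with $s\ge1$. Join $z$ to $w$ by the legs of a right isosceles triangle whose apex has height at least $s\rho/2$. Along this path the argument of $g'\dd w$ differs from that of $w-z$ by at most $\pi/4+\vartheta<\pi/2$. Within distance $s\rho/4$ of the apex, \eqref{pick} gives $|g'|\ge cs^{-\nu}\sqrt t/\rho$. Hence $|g(w)-x|\ge c\sqrt{st}$. The first bound follows from the substitution $y=g(w)$.

For the second bound, extend $U(w)=p(t,g(w),y)$ evenly across $\R$. By conformal invariance of the Dirichlet integral and the weak Neumann condition, the distribution $\Delta U$ is the even extension of $2|g'|^2\partial_tp(t,g(\cdot),y)$. Green's formula in the disc $B=B(z,\rho)$ gives
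\[
|\nabla U(z)|\le\frac C\rho\sup_B|U|+C\int_B\frac{|\Delta U(w)|}{|w-z|}\dd w\le\frac C\rho\,G_t(x-y).
\]
Here we used \eqref{gauss}, \eqref{up}, and the bound $\int_B(1+\rho/|\im w|)^{2\nu}|w-z|^{-1}\dd w\le C\rho$, which holds because $2\nu<1$. The chain rule completes the proof.
\end{proof}

\begin{prp}\label{mono}
Fix $\theta\in(\pi/4,\pi/2-\vartheta)$. For small $T$ there is a function $\Psi$ on $[0,T]\times\overline D$ with the following properties.

$(\mathrm{i})$ $\Psi(t,x)>\Psi(t,y)$ whenever $x\ne y$ and $|\arg(x-y)|\le\theta$.

$(\mathrm{ii})$ For every solution $X$ of \eqref{sde}, the process $\Psi(t,X_t)$ has a modification that is a continuous local martingale.
\end{prp}

\begin{proof}
For Borel $F$ with $|F|\le C(1+|b|)|f'|$ put
\[
\mathcal UF(t,x)=\int_0^{T-t}\int_Dp(s,x,y)F(t+s,y)\dd y\dd s,
\]
and define $\nabla\mathcal UF$ by the same formula with $\nabla_xp$. Both integrals converge absolutely, by Lemma \ref{grad} and the Cauchy--Schwarz inequality. If $|F|\le(1+|b|)|f'|$, then
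\begin{align*}
\frac{|\nabla\mathcal UF(t,x)|}{|f'(x)|}
&\le C\int_0^Ts^{-\frac12}\Bigl(\int_DG_s(x-y)(1+|b(t+s,y)|)^2\dd y\Bigr)^{\frac12}\dd s\\
&\le CT^{\frac{2-\alpha}4}\Bigl(\int_0^T\!\!\int_Ds^{\frac\alpha2-1}G_s(x-y)(1+|b(t+s,y)|)^2\dd y\dd s\Bigr)^{\frac12}
\le CT^{\frac{2-\alpha}4}.
\end{align*}
Let $\Phi=\re f$. For small $T$, the contraction principle in the norm $\sup|V|/|f'|$ gives a Borel vector field $V$ with
\[
V=\nabla\Phi+\nabla\mathcal U(b\cdot V),\qquad |V-\nabla\Phi|\le\tfrac12\cos(\theta+\vartheta)|f'| .
\]
Set $\Psi=\Phi+\mathcal U(b\cdot V)$.

To prove (i), go from $y$ to $x$ first in the direction $e^{i\theta}$ and then in the direction $e^{-i\theta}$. Since $\tan\theta>\kappa$, this path lies in $D$ apart from its endpoints. The derivative of $\Phi$ along it is at least $\cos(\theta+\vartheta)|f'|$, so $|f'|$ is integrable on the path. By Fubini's theorem $\Psi(t,x)-\Psi(t,y)$ is the line integral of $V$, which is positive.

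To prove (ii), we first show that for reflecting Brownian motion and each $t\le T$,
\begin{equation}\label{ito}
\mathcal UF(t,X_t)=\mathcal UF(0,x)+\int_0^t\nabla\mathcal UF(s,X_s)\cdot\mathrm{d}W_s-\int_0^tF(s,X_s)\dd s\quad\text{a.s.}
\end{equation}
Let $F\in C_c^\infty((0,T)\times D)$. By the Markov property, the difference of the two sides is a continuous local martingale in the filtration of $X$. By It\^o's formula it is constant while $X\in D$. By \eqref{clock} this filtration is a time change of a Brownian filtration, so the bracket is absolutely continuous in time. Since $X$ spends zero time on $\partial D$, the difference vanishes. Dominated convergence and the monotone class theorem extend \eqref{ito} to all $F$ considered above.

Take $F=b\cdot V$ and add the real part of \eqref{half}. By Proposition \ref{weak} the resulting identity holds for every solution of \eqref{sde}, with $\mathrm{d}W+b\dd s$ in place of $\mathrm{d}W$. It then reads $\Psi(t,X_t)=\Psi(0,x)+\int_0^tV(s,X_s)\cdot\mathrm{d}W_s$.
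\end{proof}

\section{Existence and uniqueness of strong solutions}

We can now prove the first half of Theorem \ref{main}.

\begin{thm}
If $\kappa<1$ and $b$ is a Kato drift, then \eqref{sde} has a strong solution and pathwise uniqueness holds.
\end{thm}

\begin{proof}
By Proposition \ref{weak} and the Yamada--Watanabe theorem, only pathwise uniqueness needs proof. We may cut $b$ off at a large time. It then suffices to work on the interval $[0,T]$ of Section 4, since the argument can be iterated.

Fix $\theta$ as in Proposition \ref{mono}. Choose $\e\in(0,1/3)$ so small that $|w'-w|\le3\e|w|$ forces the angle between $w$ and $w'$ to be less than $\min(\theta-\pi/4,\ \pi/4-\vartheta)$. Take $u$ with $\|\nabla u\|\le\e$. Let $(X,L)$ and $(Y,L')$ be solutions with the same $x$ and $W$, and put
\[
v=X-Y,\qquad \tilde v=v+u(\cdot,X)-u(\cdot,Y).
\]
For $j=1,2$ define the matrix
\[
A_j=\bigl(\partial_ju(\cdot,X)-\partial_ju(\cdot,Y)\bigr)\,\tilde v^{\top}/|\tilde v|^2
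\]
when $0<|v|\le1$, and $A_j=0$ otherwise. By \eqref{maxf}, Proposition \ref{weak} and Lemma \ref{zvon}, $\int_0^T\|A_j\|^2\dd s<\infty$. Let $J$ be the invertible matrix process solving $\mathrm{d}J=\sum_jA_jJ\dd W^j$ with $J_0=I$. Set
\[
\tau=T\wedge\inf\{t:\|J_t^{-1}-I\|\ge\e\text{ or }|v_t|\ge1\},\qquad w=J^{-1}\tilde v .
\]
By Lemma \ref{zvon} and variation of constants, on $[0,\tau]$ we have
\[
\mathrm{d}w=\gamma\dd L-\gamma'\dd L',\qquad |w-v|\le3\e|v|,\qquad |\gamma-\n(X)|\vee|\gamma'-\n(Y)|\le3\e .
\]
The normal makes an angle at most $\vartheta$ with the vertical. Hence $\gamma_2\ge|\gamma_1|$ and $\gamma_2'\ge|\gamma_1'|$.

Whenever $w_2>|w_1|$ we have $v_2>\kappa|v_1|$, so $X\in D$ and $L$ does not grow. Thus $w_2-|w_1|$ is nonincreasing on every interval on which it is positive. As $w$ starts at zero, it is never positive. The same holds for $-w_2-|w_1|$, and so $|w_2|\le|w_1|$. Consequently, at each time in $[0,\tau]$,
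\begin{equation}\label{cone}
v=0,\quad\text{or}\quad|\arg v|\le\theta,\quad\text{or}\quad|\arg(-v)|\le\theta .
\end{equation}

Let $\chi_t$ be the indicator of $\{\re v_{t\wedge\tau}<0\}$. The process $v$ is continuous and of finite variation. By \eqref{cone} it vanishes at every time at which $\chi$ switches, so $\chi_tv_t=\int_0^t\chi\dd v$. It follows that
\[
\hat X=X-\chi v,\qquad \hat Y=Y+\chi v
\]
are again solutions driven by $W$. For example, the local time of $\hat X$ is $\int(1-\chi)\dd L+\int\chi\dd L'$.

On $[0,\tau]$ either $\hat X=\hat Y$ or $|\arg(\hat X-\hat Y)|\le\theta$. By Proposition \ref{mono}, $\Psi(t,\hat X_t)-\Psi(t,\hat Y_t)$ agrees at rational times with a continuous local martingale that starts at zero and is nonnegative on $[0,\tau]$. This local martingale therefore vanishes on $[0,\tau]$. By strict monotonicity $X=Y$ on $[0,\tau]$. Then $J=I$ there, so $\tau=T$.
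\end{proof}

\section{A domain with steep bumps at all scales}

From now on $\kappa>1$ and $b=0$. In this section we construct the domain and estimate how often two nearby solutions reverse their order.

\subsection*{The domain}

Fix $\vartheta_0$ with $\pi/4<\vartheta_0<\min(\vartheta,\pi/3)$, and let $H(z)=\lambda(z+i)^{-4}$. On the real line
\[
\im H(x)=4\lambda x(1-x^2)(1+x^2)^{-4}.
\]
This function is odd and attains its maximum at some $\xi\in(0,1)$. Choose $\lambda>0$ so that
\[
\im H(\pm\xi)=\pm\vartheta_0 .
\]
By the maximum principle $|\im H|\le\vartheta_0$ on $\overline\Hp$.

Let $A\ge4$ be a constant depending only on $\kappa$, to be fixed in Lemma \ref{find}, and let $k_0\ge A^2$ be a large integer. For $k\ge k_0$ put
\[
d_{k_0}=1,\qquad d_{k+1}=\frac{d_k}{2k^2+1},\qquad \ell_k=d_{k+2}.
\]
The only interval of level $k_0$ is $[0,1]$. Divide each interval of level $k$ into $2k^2+1$ equal closed intervals and discard the middle one. The remaining ones are the intervals of level $k+1$. The points that lie in an interval of every level form a Cantor set $\mathcal C$ of positive measure.

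For an interval $I$ of level $k$, let $a_I$ be its midpoint, $\ell_I=\ell_k$, and $Q_I=B(a_I,d_{k+1}/4)$. The discs $Q_I$, taken over all levels, are disjoint. Midpoints of level $k$ are $d_k$-separated. Hence for every $z$,
\begin{equation}\label{sum}
\sum_{I:\,z\notin Q_I}\frac{\ell_I^2}{|z-a_I|^2}\le C\sum_{k\ge k_0}\frac{\ell_k^2}{d_{k+1}^2}\le\frac1{k_0}.
\end{equation}
For $k_0\le n\le\infty$ define
\[
h_n(z)=\sum_{I\text{ of level}\le n}H\Bigl(\frac{z-a_I}{\ell_I}\Bigr),\qquad g_n(z)=\int_i^ze^{h_n(w)}\dd w,\qquad \sigma_n=e^{-h_n}.
\]
On $\overline\Hp$ the term indexed by $I$ has modulus at most $\lambda\ell_I^4(|z-a_I|^2+\ell_I^2)^{-2}$. By \eqref{sum} these moduli add up to at most $2\lambda$, and $|\im h_n|\le\vartheta_0+\lambda/k_0\le\vartheta$.

Suppose $I$ has level at most $n$, and $z\in\overline\Hp$ satisfies $|z-a_I|\le3A\ell_I$. Then $z\in Q_I$, and every other midpoint is at distance at least $\ell_I$ from $z$. So \eqref{sum} gives
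\begin{equation}\label{loc}
\Bigl|h_n(z)-H\Bigl(\frac{z-a_I}{\ell_I}\Bigr)\Bigr|\le\frac\lambda{k_0},\qquad |h_n'(z)|\le\frac{8\lambda}{\ell_I}.
\end{equation}

Every difference quotient of $g_n$ is an average of $e^{h_n}$ over a segment. Its argument lies in $[-\vartheta,\vartheta]$, and its modulus lies in $[C_0^{-1},C_0]$ with $C_0=e^{2\lambda}/\cos\vartheta$. Thus $g_n$ is a bi-Lipschitz map of $\overline\Hp$ onto the closure of a $\kappa$-domain. The domain of Theorem \ref{main}(ii) is
\[
D=g_\infty(\Hp).
\]

\subsection*{Two solutions in the approximating domains}

Fix a finite $n$. \emph{No constant below depends on $n$.} Since $\sigma_n$ is Lipschitz on $\overline\Hp$, equation \eqref{half} with $\sigma=\sigma_n$ has unique strong solutions. Two solutions $Z,Z'$ driven by the same $W$, with boundary terms $K,K'$, form a strong Markov pair. Write
\[
\zeta=Z-Z'=M+iN,\qquad \mu_t=\int_0^t\bigl(\sigma_n(Z_s)-\sigma_n(Z_s')\bigr)\dd W_s,\qquad \mu_t^*=\sup_{s\le t}|\mu_s| .
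\]
Then
\begin{equation}\label{MN}
M=M_0+\re\mu,\qquad N=N_0+\im\mu+K-K',\qquad \langle M\rangle=\langle N\rangle .
\end{equation}
The process $K$ grows only when $N\le0$, and $K'$ only when $N\ge0$. Considering the last zero of $N$ in $[s,t]$, we obtain
\begin{equation}\label{N}
|N_t|\le|N_s|+2\mu_t^*,\qquad s\le t .
\end{equation}
Let $\Lambda$ be the local time of $M$ at zero, so that $|M|-\Lambda$ is a martingale.

We record two further facts. Apply It\^o's formula to $\phi(\im Z)$, where $\phi''=I_{[0,y]}$ and $\phi'(0)=0$. This gives
\begin{equation}\label{occ}
E\int_0^tI_{\{\im Z_s\le y\}}\dd s\le Cy\sqrt t .
\end{equation}
Next, on any time interval in which neither particle touches $\R$, the vector
\[
v=g_n(Z)-g_n(Z')
\]
is constant, so $|\zeta|$ changes by a factor of at most $C_0^2$. We call such a piece of trajectory a \emph{free move}. A move remains free as long as $\im Z$ exceeds $C_0^2$ times the initial value of $|\zeta|$. During a free move $Z$ is a time changed planar Brownian motion.

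The next lemma describes a short visit to the boundary.

\begin{lem}\label{step}
Let $\eta>0$ be small, depending only on $\kappa$. Let $I$ have level at most $n$, and write $\ell=\ell_I$. Suppose $|Z_0-a_I|\le A\ell$ and $0<|\zeta_0|\le\eta^3\ell$. Let $\rho$ be the exit time of $Z$ from the square with centre $Z_0$ and side $2\eta\ell$. With probability at least $1/5$ both of the following hold:

$(\mathrm{i})$ $\im Z_\rho\ge\eta\ell$ and $\mu_\rho^*\le\sqrt\eta\,|\zeta_0|$;

$(\mathrm{ii})$ if $\im Z_0\le2\eta^2\ell$, then $|N_\rho|\le2\sqrt\eta\,|\zeta_0|$.
\end{lem}

\begin{proof}
We have $E\rho\le C\eta^2\ell^2$. Until $\mu^*$ reaches $\sqrt\eta|\zeta_0|$, \eqref{MN} and \eqref{N} give $|\zeta|\le2|\zeta_0|$. Before this time and $\rho$, \eqref{loc} gives $|\sigma_n(Z)-\sigma_n(Z')|\le C|\zeta_0|/\ell$. Hence
\[
P(\mu_\rho^*\ge\sqrt\eta|\zeta_0|)\le C\eta .
\]
Reflection only pushes upwards, so $Z$ leaves the square through its top side with probability at least $1/4$.

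Suppose $\im Z_0\le2\eta^2\ell$. By \eqref{clock} and Brownian scaling, $P(K_\rho\le2\eta^3\ell)\to0$ as $\eta\to0$. On the event where $K_\rho>2\eta^3\ell$ and $\mu_\rho^*\le|\zeta_0|$, the process $N$ vanishes somewhere in $[0,\rho]$. Indeed, otherwise $N<0$ throughout, so $K_\rho'=0$, and \eqref{MN} gives $K_\rho\le2|\zeta_0|\le2\eta^3\ell$. Now (ii) follows from \eqref{N}.
\end{proof}

The following lemma is the only place where $\vartheta_0>\pi/4$ is needed.

\begin{lem}\label{flip}
There are constants $\e_0,R_0,c>0$ with the following property. Let $I$ have level at most $n$. Suppose $|Z_0-a_I|\le A\ell_I$ and $0<|\zeta_0|\le\e_0\ell_I$. Suppose also that either $\im Z_0\ge\ell_I/2$ or $|\zeta_0|\le10|M_0|$. Let $\tau$ be the first time at which $|Z-a_I|\ge2A\ell_I$ or $|\zeta|\notin(|\zeta_0|/R_0,R_0|\zeta_0|)$. Then
\[
E\Lambda_\tau\ge c|\zeta_0| .
\]
\end{lem}

\begin{proof}
Write $\ell=\ell_I$. Take $R_0=100C_0^4$ and $\e_0=\eta^3/(R_0C_0^2)$. Let $B_\pm$ be the discs with centres $a_I\pm\xi\ell+i\eta^2\ell$ and radius $\eta^2\ell/2$. By \eqref{loc}, when $Z$ is within $2\eta\ell$ of $B_\pm$ and $|\zeta|\le\eta^3\ell$,
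\begin{equation}\label{arg}
\arg\zeta=\arg v\mp\vartheta_0+O(\eta+1/k_0).
\end{equation}
We take $\eta$ small and $k_0$ large, and prescribe four successive moves. The free moves take place in $\{|z-a_I|<2A\ell,\ \im z>\eta^2\ell/4\}$. By Lemma \ref{step}, the support theorem and scaling, each move has conditional probability bounded below.

\emph{First move.} If $\im Z_0<\ell/2$, use Lemma \ref{step}(i) to lift $Z$ to height at least $\eta\ell$. During this move $|\zeta_0|/20\le|M|\le|\zeta|\le2|\zeta_0|$.

Replacing $(\zeta,v)$ by $(-\zeta,-v)$ in the notation if necessary, we may now assume $|\arg v|\le\pi/2$. We treat the case $\arg v\ge0$. In the other case, exchange $B_+$ and $B_-$ and change the signs of the angles.

\emph{Second move.} Move freely to $B_+$. Since $|\arg v-\vartheta_0|\le\vartheta_0<\pi/3$, \eqref{arg} gives $M\ge|\zeta|/2$ on arrival.

\emph{Third move.} Use both parts of Lemma \ref{step}. During this move $M$ stays positive and $|\zeta|$ changes by a factor between $1/4$ and $2$. At its end $\im Z\ge\eta\ell$ and $\arg\zeta=O(\sqrt\eta)$. By \eqref{arg}, $\arg v=\vartheta_0+O(\sqrt\eta+1/k_0)$.

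\emph{Fourth move.} Move freely to $B_-$. On arrival $\arg\zeta=2\vartheta_0+O(\sqrt\eta+1/k_0)$. Since $\cos2\vartheta_0<0$, we have $M\le-c_1|\zeta_0|$ for some $c_1>0$.

All four moves occur before $\tau$. Let $\tau_0$ be the first zero of $M$, and let $\tau_1$ be the first later time at which $|M|=c_1|\zeta_0|$. We have shown that $P(\tau_1<\tau)\ge c$. By optional stopping,
\[
E\Lambda_\tau\ge E\bigl[|M_{\tau_1\wedge\tau}|;\ \tau_0<\tau\bigr]\ge cc_1|\zeta_0| .\qedhere
\]
\end{proof}

Put $r_k=\e_1\ell_k$, where $\e_1>0$ is a small constant with $4C_0^2\e_1\le\e_0$. Put also
\[
R=10C_0^2R_0,\qquad \mathcal G_k=\{M+iN:\ |M|=r_k,\ |N|\le2r_k\}.
\]
In part (i) of the next lemma the position of the pair is arbitrary, and there is no loss as $k$ grows.

\begin{lem}\label{find}
There are constants $k_1,c,q>0$ such that the following hold for $k_1\le k\le n$.

$(\mathrm{i})$ Suppose $\zeta_0\in\mathcal G_k$, and let $\tau$ be the exit time of $|\zeta|$ from $(r_k/R,Rr_k)$. Then $E\Lambda_\tau\ge cr_k$.

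$(\mathrm{ii})$ Suppose $Z_0\in\mathcal C$ and $\delta:=|\zeta_0|\in[r_{k+1},r_k]$. Let $\tau$ be the first time at which $\im Z=2d_k$ or $|\zeta|\notin(\delta/R,R\delta)$. Then $E\Lambda_\tau\ge ck^{-q}d_k$.
\end{lem}

\begin{proof}
(i) Write $r=r_k$. Let $\mathcal N$ be the union of the closed discs $\overline B(a_I,A\ell_I)$ over all $I$ of level at most $k$. Let $\rho$ be the first time at which $Z\in\mathcal N$ or $|\mu|=r/2$. It is finite by recurrence. On $[0,\rho]$ we have $|M|\ge r/2$ and $|\zeta|\le4r$, by \eqref{MN} and \eqref{N}. We claim that
\begin{equation}\label{claim}
E|\mu_\rho|^2\le r^2/8 .
\end{equation}
Granted this, $Z_\rho\in\mathcal N$ with probability at least $1/2$, and Lemma \ref{flip} applied at time $\rho$ proves (i).

To prove \eqref{claim}, assume $Z_0\notin\mathcal N$ and put $h^*=h_n-h_k$. Then
\[
|\sigma_n(Z)-\sigma_n(Z')|^2\le C\bigl(|h_k(Z)-h_k(Z')|^2+|h^*(Z)|+|h^*(Z')|\bigr).
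\]
For the large bumps we use
\[
F(z)=\sum_{I\text{ of level}\le k}\frac{\ell_I^2}{|z-a_I|^2},\qquad \Delta F(z)=4\sum_{I\text{ of level}\le k}\frac{\ell_I^2}{|z-a_I|^4}.
\]
By \eqref{sum}, $F\le2A^{-2}$ outside $\mathcal N$. Before $\rho$, the segment $[Z,Z']$ is at distance at least $|Z-a_I|/2\ge\ell_I$ from each of these midpoints. By the Cauchy--Schwarz inequality,
\[
|h_k(Z)-h_k(Z')|^2\le Cr^2\Bigl(\sum_{I\text{ of level}\le k}\frac{\ell_I^2}{|Z-a_I|^3}\Bigr)^2\le Cr^2F(Z)\,\Delta F(Z).
\]
The normal derivative of $F$ on $\R$ is zero, so It\^o's formula gives $E\int_0^\rho\Delta F(Z_s)\dd s\le CA^{-2}$. Hence the large bumps contribute at most $CA^{-4}r^2$ to $E|\mu_\rho|^2$, where $C$ depends only on $\kappa$. We fix $A$ so that this is at most $r^2/16$.

For the small bumps, let $J$ run over the intervals with level in $(k,n]$, and let $I(J)$ be the interval of level $k$ containing $J$. Set
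\[
U(z)=\sum_J\ell_J^2\log\frac{|z-a_J|^2+\ell_J^2}{|z-a_{I(J)}|^2}.
\]
We consider $U$ on the set of points of $\overline\Hp$ at distance at least $\ell_k$ from all midpoints of level $k$. Both $Z$ and $Z'$ stay in this set until $\rho$. There $U$ has zero normal derivative on $\R$, and
\[
\Delta U(z)=4\sum_J\frac{\ell_J^4}{(|z-a_J|^2+\ell_J^2)^2}\ge c|h^*(z)| .
\]
At most five intervals $I$ of level $k$ satisfy $|z-a_I|\le2d_k$. For $J$ inside them, the logarithm is at most $C\log(1/\ell_J)$ in modulus. For $J$ inside any other $I$ it is at most $Cd_k/|z-a_I|$, and these bounds add up over $I$ to at most $C\log(2/d_k)$. Each $I$ contains at most $d_k/d_j$ intervals of level $j$. Since $\ell_j/d_j\le\ell_k/d_k$ and $\log(1/\ell_j)\le Cj\log j$,
\[
|U|\le C\sum_{j>k}\frac{d_k}{d_j}\ell_j^2\log\frac1{\ell_j}\le C\ell_k^2\sum_{j>k}\frac{d_j}{d_k}\,j\log j\le C\ell_k^2\,\frac{\log k}k .
\]
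By It\^o's formula for $U(Z)$ and $U(Z')$, the small bumps contribute at most $C\ell_k^2(\log k)/k$. This is at most $r^2/16$ for $k\ge k_1$, which proves \eqref{claim}.

\medskip

(ii) Let $I$ be an interval of level $k$ containing $Z_0$. For small $c_2$, with probability at least $3/4$ neither particle moves further than $\delta/4$ by time $c_2\delta^2$. By \eqref{occ}, for small $c_3$, with probability at least $3/4$ there is a moment before $c_2\delta^2$ at which both have height at least $c_3\delta$. So with probability at least $1/2$ we reach such a moment while $\delta/2\le|\zeta|\le3\delta/2$.

At this moment $g_n(Z)$ and $g_n(Z')$ are at distance at least $c\delta$ from the boundary of the $\kappa$-domain $g_n(\Hp)$. Until one of them reaches it, both move by the increments of $W$. With probability bounded below, $W$ follows a vertical tube of width $c\delta$ and length $C\delta$. This is a free move, and for suitable constants it brings $Z$ to a height between $4C_0^2\delta$ and $C_1\delta$. We take $\e_1\le1/C_1$, so that $C_1\delta\le\ell_k$.

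Now let $Z$ travel up to height $d_k$, across, and down to $B(a_I+i\ell_k,\ell_k/2)$, along a chain of overlapping discs whose radii are a quarter of the heights of their centres. The move remains free. The chain has $O(\log(d_k/\delta))$ discs, so it is followed with probability at least $c(\delta/d_k)^C$. Lemma \ref{flip} then gives $E\Lambda_\tau\ge c(\delta/d_k)^C\delta$. Since $d_k/\delta\le d_k/r_{k+1}\le Ck^6$, this proves (ii).
\end{proof}

\section{Non-existence of strong solutions}

In this section we keep two solutions apart by small pushes. We show that the total push tends to zero as $n\to\infty$, while the separation does not.

Fix $z\in\overline\Hp$ and $T>0$. Constants may now depend on $T$. Increase $k_1$ so that $3R^2r_{k+1}<r_k$ for $k\ge k_1$. For $n>k_1$ put $\e=r_{n+1}$.

Start both particles at $z$ and let them evolve as in Section 6, with one change. Whenever $|\zeta|\le\e$, in particular at time $0$, shift $Z'$ horizontally so that $|M|$ increases by $2\e$. Just after such a \emph{push}, $2\e\le|\zeta|\le3\e$. Since $\sigma_n$ is bounded, the number of pushes in $[0,T]$ has finite expectation. We take all processes right continuous, so $|\zeta_t|>\e$ for all $t$.

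From now on $\Lambda$ denotes the local time of $M$ at zero plus $2\e$ times the number of pushes. Then $|M|-\Lambda$ is a martingale starting at zero. A push increases $M^2$ by at most $4\e\cdot2\e$. Therefore
\[
(E\Lambda_T)^2=(E|M_T|)^2\le EM_T^2\le C+4\e E\Lambda_T,
\]
and so $E\Lambda_T\le C$. For $k_1\le k\le n$ set
\[
e_k=E\int_{[0,T]}I_{\{|\zeta_t|<r_k/R\}}\dd\Lambda_t .
\]
Each $e_k$ counts all the pushes in $[0,T]$.

We use the following counting argument twice. Let $S_1\le S_1'\le S_2\le\cdots$ be stopping times such that $|\zeta|\le Rr_k$ on each $[S_j,S_j']$. Suppose that $E[\Lambda_{S_j'}-\Lambda_{S_j}\mid\mathcal F_{S_j}]\ge a$ on $\{S_j\le T\}$, and let $\nu=\#\{j:S_j\le T\}$. Then
\begin{equation}\label{count}
a\,E\nu\le E\sum_j\bigl(\Lambda_{S_j'\wedge T}-\Lambda_{S_j\wedge T}\bigr)+Rr_k .
\end{equation}
Indeed, at most one of the intervals counted by $\nu$ extends beyond $T$. By optional stopping, the expected growth of $\Lambda$ on its part after $T$ is at most $Rr_k$.

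\begin{prp}\label{decay}
There are $C$ and $\varrho\in(0,1)$, independent of $n$, such that $e_k\le C\varrho^k$ for $k_1\le k\le n$.
\end{prp}

\begin{proof}
Fix $k\in(k_1,n]$ and write $r=r_k$. Put $S_0'=0$. Let $S_j$ be the first time after $S_{j-1}'$ at which $\zeta\in\mathcal G_k$, and let $S_j'$ be the next exit time of $|\zeta|$ from $(r/R,Rr)$. On $[S_j,S_j']$ there is no push, and $r_k/R\le|\zeta|<r_{k-1}/R$. Hence Lemma \ref{find}(i) and \eqref{count} give
\begin{equation}\label{lower}
cr\,E\nu\le e_{k-1}-e_k+Rr .
\end{equation}

For a bound in the other direction, consider
\[
\psi(\zeta)=\frac{\bigl((|M|+r)^2-N^2\bigr)^+}{2r}.
\]
In It\^o's formula for $(|M|+r)^2-N^2$ the two brackets cancel, by \eqref{MN}. The boundary term $-2N\dd(K-K')$ is nonnegative. The local time and the pushes contribute at least $2r\dd\Lambda$. Since $\psi>0$ when $|\zeta|<r$, Tanaka's formula shows that
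\[
\psi(\zeta_t)-\int_{[0,t]}I_{\{|\zeta_s|<r\}}\dd\Lambda_s
\]
is a local submartingale.

Let $\tilde\psi=\psi\,I_{\{|M|\le r\}}$, so that $0\le\tilde\psi\le2r$. Near each point outside $\mathcal G_k$, either $\tilde\psi=\psi$, or $\tilde\psi=0$ and $|\zeta|>r$. So the submartingale property also holds for $\tilde\psi$ on $[S_{j-1}',S_j)$. At time $S_j$ the process $\tilde\psi(\zeta)$ can only jump upwards. Therefore the expected increase of $\int I_{\{|\zeta|<r\}}\dd\Lambda$ on $[S_{j-1}',S_j]\cap[0,T]$ is at most $2rP(S_{j-1}'\le T)$. For $j=1$ this includes the initial push. The intervals $[S_j,S_j']$ contribute nothing to $e_k$. Summing over $j$,
\begin{equation}\label{upper}
e_k\le2r(1+E\nu).
\end{equation}

By \eqref{lower} and \eqref{upper}, $e_k\le C(e_{k-1}-e_k)+Cr_k$, and hence
\[
e_k\le\frac C{C+1}\,e_{k-1}+r_k .
\]
Since $e_{k_1}\le E\Lambda_T\le C$ and $r_k$ decays faster than any exponential, the proposition follows.
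\end{proof}

The next result says that the particles are rarely close when $Z$ visits the Cantor set.

\begin{prp}\label{rare}
There are numbers $\omega_k\to0$, independent of $n$, such that for $k_1<k\le n$,
\[
E\int_0^TI_{\mathcal C}(Z_t)\,I_{\{|\zeta_t|\le r_k\}}\dd K_t\le\omega_k .
\]
\end{prp}

\begin{proof}
For $k_1<k\le n$ put
\[
m_k=E\int_0^TI_{\mathcal C}(Z_t)\,I_{\{r_{k+1}\le|\zeta_t|\le r_k\}}\dd K_t .
\]
Put $S_0'=0$. Let $S_j$ be the first time $t\ge S_{j-1}'$ at which $Z_t\in\mathcal C$ and $r_{k+1}\le|\zeta_t|\le r_k$. Let $S_j'$ be the earlier of the next push and the time $\tau$ of Lemma \ref{find}(ii), measured from $S_j$. Since $\im Z-K$ is a martingale and $\im Z\le2d_k$ on $[S_j,S_j']$, we have
\[
m_k\le2d_k\,E\nu .
\]

Write $\delta=|\zeta_{S_j}|$. A push can precede $\tau$ only if $\delta<R\e$. In that case the pair without pushes would still collect, up to $\tau$, an expected local time of at most $R\delta\le R^2\e$, whereas the push adds $2\e$ to $\Lambda$. So Lemma \ref{find}(ii) gives
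\[
E[\Lambda_{S_j'}-\Lambda_{S_j}\mid\mathcal F_{S_j}]\ge cR^{-2}k^{-q}d_k .
\]
On $[S_j,S_j']$ we have $|\zeta|\le Rr_k<r_{k-1}/R$. By \eqref{count} and Proposition \ref{decay},
\[
m_k\le Ck^q(e_{k-1}+Rr_k)\le Ck^q\varrho^k .
\]
Since $|\zeta|>r_{n+1}$ at all times, we may take $\omega_k=C\sum_{j\ge k}j^q\varrho^j$.
\end{proof}

We can now prove the second half of Theorem \ref{main}.

\begin{thm}
Let $D=g_\infty(\Hp)$, $b=0$ and $x\in\overline D$. Then \eqref{sde} has two solutions, driven by the same Brownian motion, that differ with positive probability on every interval $[0,T]$ and almost surely on $[0,\infty)$. It has no strong solution on any interval $[0,T]$.
\end{thm}

\begin{proof}
Let $z=g_\infty^{-1}(x)$, and now write $Z^n,Z'^n,K^n$ for the processes above. Let $\beta$ be a standard reflecting Brownian motion in $\overline\Hp$ started at $z$, and let $\Gamma_t$ be the boundary local time that it accumulates on $\mathcal C$ by time $t$. Since $\mathcal C$ has positive measure, $P(\Gamma_t>0)>0$ for every $t>0$. By recurrence $P(\Gamma_t>0)\to1$ as $t\to\infty$.

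Put $c_0=e^{-4\lambda}$. By \eqref{clock}, $\int_0^TI_{\mathcal C}(Z^n)\dd K^n$ stochastically dominates $\Gamma_{c_0T}$. So Proposition \ref{rare} and Markov's inequality give, for $a>0$ and $k_1<k\le n$,
\begin{equation}\label{sep}
P\Bigl(\sup_{t\le T}|Z^n_t-Z'^n_t|<r_k\Bigr)\le P(\Gamma_{c_0T}\le a)+\frac{\omega_k}a .
\end{equation}

By Proposition \ref{decay}, the expected total size of the pushes in $[0,T]$ is at most $e_n\le C\varrho^n$, which tends to zero. The martingale parts of $Z^n$ and $Z'^n$ have bounded integrands, and the Skorokhod map is continuous. Hence $(W,Z^n,Z'^n)$, together with the martingale parts and boundary terms, converges in law along a subsequence, locally uniformly in time. The limit $(W,Z,Z')$ is continuous, and $W$ is a Brownian motion in its filtration.

The functions $\sigma_n$ are uniformly bounded and converge to $\sigma_\infty$ locally uniformly in $\Hp$. Estimate \eqref{occ} holds for both particles, since horizontal pushes do not affect its proof. So the stochastic integrals pass to the limit, and both $Z$ and $Z'$ solve \eqref{half} with $\sigma=\sigma_\infty$, starting at $z$.

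By Lemma \ref{conf}, $X=g_\infty(Z)$ and $Y=g_\infty(Z')$ solve \eqref{sde}. In \eqref{sep} let $n\to\infty$ along the subsequence, then $k\to\infty$, and finally $a\to0$. We obtain
\[
P(X=Y\text{ on }[0,T])\le P(\Gamma_{c_0T}=0).
\]
The right side is less than $1$, and it tends to $0$ as $T\to\infty$.

Finally, suppose that some solution on $[0,T]$ were a measurable function of its driving Brownian motion. By Lemma \ref{conf} the joint law of a solution and its Brownian motion is unique. So $X$ and $Y$ would both equal that function of $W$ on $[0,T]$, which is a contradiction.
\end{proof}

\end{document}
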